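\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defn}[prop]{Definition}
\newtheorem{qu}[prop]{Question}
\numberwithin{equation}{section}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\F{\mathbb F}
\newcommand\PP{\mathbb P}
\newcommand\Sph{\mathbb S}
\newcommand\X{\mathscr X}
\newcommand\Y{\mathscr Y}
\newcommand\cD{\mathscr D}
\newcommand\cN{\mathscr N}
\newcommand\cT{\mathscr T}
\newcommand\eps{\varepsilon}
\newcommand\db{\bar\partial}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}
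\title{Rational curves and the homotopy type of essential skeleta}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove, in every dimension, that the dual complex of a log Calabi--Yau pair $(Y,B)$ with maximal intersection is homotopy equivalent to a sphere when $Y$ is smooth, $B$ is anticanonical and $Y\setminus B$ is affine. This covers all such pairs on Fano manifolds. We prove the same for the essential skeleton of every maximal degeneration of Calabi--Yau complete intersections in projective space. Both results follow from a contractibility theorem for rational maps from $\PP^1$ to a rationally connected manifold.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Let $X\to\Delta^*$ be a degeneration of $n$-dimensional Calabi--Yau manifolds with semi-stable reduction. In the hybrid topology the fibers $X_t$ converge to the Berkovich space $X^{\rm an}$, which retracts onto a canonical polyhedron, the \emph{essential skeleton} $\Sk(X)$ \cite{NX}. This polyhedron governs the limit of the K\"ahler--Einstein metrics. Their volume forms converge to a Lebesgue measure on it \cite{BJ}, in contrast with the Dirac masses found by Pille-Schneider in negative curvature \cite{PS}. The convergence of the potentials, asked for in \cite[Question 4.1]{PS}, was proved by Li \cite{Li1}, and the metric SYZ conjecture is now known on the generic region \cite{Li2,BL}.

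The shape of the skeleton is much less understood. Suppose that the degeneration is \emph{maximal}, meaning that $\dim\Sk(X)=n$, and that the fibers are simply connected with $h^{i,0}=0$ for $0<i<n$. A conjecture going back to Kontsevich and Soibelman predicts that $\Sk(X)$ is an $n$-sphere; see \cite{KS}, \cite[Question 7]{KX} and \cite[\S1.3]{PS}.

The conjecture has a counterpart for a log canonical pair $(Y,B)$ with $K_Y+B\sim0$. The divisors of log discrepancy zero on a log resolution have a dual complex $\cD(Y,B)$, and the pair has \emph{maximal intersection} if $\dim\cD(Y,B)=\dim Y-1$. These complexes occur as the links of essential skeleta, and they are expected to be finite quotients of spheres \cite[Question 4]{KX}.

Nicaise--Xu \cite{NX} and Koll\'ar--Xu \cite{KX} controlled the rational cohomology and the fundamental group. This settles the first question for $n\le3$ and the second for $\dim Y\le4$, with one more dimension in the simple normal crossing case. Other results require special boundaries or special birational models \cite{Da,Ma,MM}. In higher dimension one has to control the torsion in the integral homology, which Koll\'ar and Xu single out as inaccessible to their methods. We do this for two classes of examples.

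\begin{theoA}
Let $Y$ be a smooth projective variety of dimension $n+1\ge3$, and let $B\in|-K_Y|$ be such that $(Y,B)$ is log canonical with maximal intersection. Assume that $Y\setminus B$ is affine, which is automatic if $Y$ is Fano. Then $\cD(Y,B)$ is homotopy equivalent to $\Sph^n$.
\end{theoA}

\begin{theoB}
Let $X\subset\PP^N\times\Delta^*$ be an algebraic family of smooth Calabi--Yau complete intersections of dimension $n\ge2$. Assume that $X$ has semi-stable reduction and is maximally degenerate. Then $\Sk(X)$ and $X^{\rm an}$ are homotopy equivalent to $\Sph^n$.
\end{theoB}

The divisor $B$ need not have normal crossings, and nothing is assumed about the limit of $X_t$ in $\PP^N$. Both theorems concern the homotopy type. We obtain a homeomorphism under an additional hypothesis (Corollary \ref{homeo}), and we do not settle the two conjectures in full generality.

These results are deduced from a general statement on rational curves. Let $Z$ be a projective variety and $K$ a compact metric space. A \emph{family of rational maps} to $Z$ over $K$ is a collection of morphisms $f_\kappa:\PP^1\to Z$ of bounded degree, such that $(\kappa,z)\mapsto f_\kappa(z)$ is continuous outside a closed \emph{exceptional set} $\Sigma\subset K\times\PP^1$ whose fibers over $K$ are finite of bounded cardinality. Bubbles may thus appear and disappear in a family.

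\begin{theoC}
Let $Z$ be a smooth projective rationally connected variety. Every family of rational maps to $Z$ over a sphere extends to a family over the ball.
\end{theoC}

For varieties covered by open subsets of affine space, the algebraic counterpart of this statement is Gaitsgory's contractibility theorem \cite{Ga}. Our proof makes a smooth map holomorphic by grafting many small rational curves onto it. This idea is due to Donaldson \cite{Do}, following Taubes, and was developed by Gournay \cite{Go}. We need it in families with bubbling, and give a complete proof.

Here is how Theorem C is used. There is no evident way of choosing points in the strata of a normal crossing variety continuously over its dual complex. Our strata are rationally connected, so Theorem C allows us to choose rational curves instead. The Calabi--Yau condition then gives a Lefschetz theorem for the spaces of curves, because the number of parameters of a free curve $f$ exceeds $B\cdot f$ by exactly $\dim Y$, whatever its degree. The strategy was suggested by the use of two-spheres in the sphere theorem of Micallef and Moore \cite{MiMo}.

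Section 1 reduces Theorems A and B to a vanishing statement modulo $p$, and Section 2 contains the Lefschetz theorems. We deduce Theorems A and B in Section 3, and prove Theorem C in Section 4. The last section gives some consequences.

\subsubsection*{Conventions and notation}
Varieties are complex and carry the Euclidean topology, and cohomology is sheaf cohomology. Degrees and distances refer to fixed projective embeddings. We give $\PP^1$ its round metric, with distance $|z-w|$, and its invariant probability measure. A morphism $f:\PP^1\to Z$ is \emph{free} if $f^*TZ$ is globally generated. This holds for constant maps, and whenever the global sections span one fiber.

\section{Skeleta and rational maps}
\subsection{Dual complexes}
In the setting of Theorem A, let $\mu:Y'\to Y$ be a log resolution which is an isomorphism over $V=Y\setminus B$. We embed $Y'$ in $\PP^r$ and set $D=\mu^{-1}(B)_{\rm red}$.

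In the setting of Theorem B, a finite base change does not alter the skeleton \cite[\S4.1]{NX}. By \cite{KKMS} we may thus assume that a semi-stable model $\X$ is obtained from the closure of $X$ by blowing up an ideal containing a power of $t$. Blowing up the corresponding ideal on $\PP^N\times\Delta$ gives $\X\subset\Y\subset\PP^r\times\Delta$, and isomorphisms $\iota_t:\PP^N\to\Y_t$ for $t\ne0$. We set $D=\X_0$.

In both cases $D=D_1\cup\dots\cup D_h$ has simple normal crossings. We arrange by subdivision that the non-empty intersections $D_J=\bigcap_{i\in J}D_i$ are connected, so that the dual complex $\cD$ of $D$ is simplicial. Let $S\subset\cD$ be the subcomplex $\cD(Y,B)$, respectively $\Sk(X)$. We use the following known facts.

\begin{prop}\label{known}\leavevmode
\begin{enumerate}
\item The inclusion $S\subset\cD$ is a homotopy equivalence. In Theorem B, so is $S\subset X^{\rm an}$.
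\item The $n$-dimensional complex $S$ is simply connected, and $H^n(S,\Q)=\Q$.
\item For every simplex $J$ of $S$, the stratum $D_J$ is rationally connected. In Theorem A, so are $Y$ and $Y'$.
\end{enumerate}
\end{prop}

Indeed, the relative minimal model program leads to a dlt Calabi--Yau model. It collapses $\cD$ onto $S$, and is an isomorphism at the generic points of the strata of $S$; see \cite[Cor.~22]{dFKX} and \cite{NX}. For (2), see \cite[Thm.~2, \S\S32--34]{KX} and \cite[\S4.1]{NX}. Every stratum of the dlt model is a log Calabi--Yau pair with a zero-dimensional stratum, so (3) follows from \cite[\S18]{KX}.

By (1), (2) and the theorems of Hurewicz and Whitehead, Theorems A and B reduce to the following assertion, for every prime $p$:
\begin{equation}\label{goal}
H^k(\cD,\F_p)\longrightarrow H^k(S,\F_p)\quad\text{is zero for }0<k<n.
\end{equation}

\subsection{Families of rational maps}
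For $Z\subset\PP^r$ closed and algebraic, let $R_d(Z)$ be the set of morphisms $\PP^1\to Z$ of degree at most $d$, with the distance $\int\dist(f(z),g(z))$. Its topology is that of convergence in measure. It is compact, being a continuous image of the set of unit tuples of binary forms of degree $d$ that satisfy the equations of $Z$. A family of rational maps over $K$ gives a continuous map $K\to R_d(Z)$.

Put $\ell_i(f)=\int\dist(f(z),D_i)$. Choose $\eta_0>0$ such that $\sum_{i\in J}\dist(\cdot,D_i)\ge h\eta_0$ on $\PP^r$ whenever $D_J=\emptyset$. On the set $\cN$ of morphisms $f:\PP^1\to\PP^r$ with $\min_i\ell_i(f)<\eta_0$, we obtain a continuous map
\[\nu:\cN\to\cD\]
by taking barycentric coordinates proportional to $\max(\eta_0-\ell_i(f),0)$. Since $\PP^1$ is irreducible, $\cN$ contains a neighbourhood of $R_d(D)$ in $R_d(\PP^r)$.

The following is the consequence of Theorem C that we need. Let $S_i\subset S$ be the set where the $i$-th barycentric coordinate is at least $1/(n+2)$. The interiors of the $S_i$ cover $S$.

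\begin{lem}\label{section}
There is a family of rational maps $(g_\kappa)_{\kappa\in S}$ to $D$ such that $g_\kappa(\PP^1)\subset D_i$ for $\kappa\in S_i$. If $f:S\to R_d(\PP^r)$ is continuous and at distance less than $\eta_0$ from $g$, then $\nu\circ f$ is defined and is homotopic to the inclusion $S\subset\cD$.
\end{lem}
\begin{proof}
Triangulate $S$ so that the $S_i$ are subcomplexes. For a simplex $\sigma$, the set $J(\sigma)=\{i:\sigma\subset S_i\}$ is non-empty and spans a simplex of the original complex $S$. It can only grow on passing to a face. We construct $g$ on $\sigma$, with values in $D_{J(\sigma)}$, by induction on $\dim\sigma$ and Theorem C.

Let $\kappa'$ be the point with coordinates proportional to $\max(\kappa_i-1/(n+2),0)$. It lies in a common simplex with $\kappa$, and in a common simplex with $\nu(f_\kappa)$. Two linear homotopies finish the proof.
\end{proof}

Call a family $(f_\kappa)$ \emph{stably free} if, for all sequences $\kappa_j\in K$ and $M_j\in{\rm Aut}(\PP^1)$ such that $f_{\kappa_j}\circ M_j$ converges locally uniformly outside a finite set, the limit is free. The next statement is proved in Section 4, together with Theorem C.

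\begin{prop}\label{perturb}
Let $Z$ be smooth, projective and rationally connected, and let $Z_0\subsetneq Z$ be Zariski closed. For every family $(g_\kappa)$ of rational maps to $Z$, there are stably free families $(f^\delta_\kappa)$, for small $\delta>0$, with no member contained in $Z_0$, such that $f^\delta_\kappa\to g_\kappa$ in measure, uniformly in $\kappa$, as $\delta\to0$. Their degrees and numbers of exceptional points are bounded in terms of $Z$, $Z_0$ and the corresponding bounds for $g$.
\end{prop}

\section{Lefschetz theorems for spaces of curves}
\subsection{Free curves}
We work in the setting of Theorem A. For a curve class $\beta$, let $M_\beta$ be the space of free morphisms $\PP^1\to Y$ of class $\beta$ not contained in $B$. It is smooth of dimension $n+1+b$, where $b=B\cdot\beta$. Each $f\in M_\beta$ has a lift $f'$ to $Y'$, of bounded degree, which depends continuously on $f$ for convergence in measure. Put $\ell(f)=\int\dist(f(z),B)$.

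A stable map of genus zero to $\PP^1\times Y$ of class $(1,\beta)$ has a unique \emph{main component}, mapping isomorphically to $\PP^1$. Let $G_\beta$ be the open substack of those stable maps whose components are all free in $Y$, and whose main component is not contained in $B$. It is a smooth Deligne--Mumford stack. It contains $M_\beta$ as the complement of a normal crossing divisor $\partial G_\beta$, whose strata are indexed by dual trees. Taking the main component gives a continuous map $q:G_\beta\to R_d(Y)$. On each stratum, $q$ is a smooth morphism to some $M_{\beta'}$, because evaluation at a point is smooth on spaces of free curves \cite[II.3.5]{Ko}.

\begin{lem}\label{lef}
On the coarse space of $G_\beta$, set $A_\eta=\partial G_\beta\cup\{\ell\circ q\le\eta\}$. Then
\[\varinjlim_{\eta\to0}H^j(G_\beta,A_\eta;\F_p)=0\qquad\text{for }j\le n.\]
\end{lem}
\begin{proof}
Write $H^*_\Phi$ for cohomology with supports in the closed sets on which $\ell\circ q$ has a positive lower bound. We first show that
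\begin{equation}\label{van}
H^j_\Phi(T,L)=0\qquad(j\le n)
\end{equation}
for every variety $T$ smooth over $M_\beta$ and every $\F_p$-local system $L$ on $T$.

Let $x:V\to\C^a$ be a closed embedding and $\sigma$ an equation of $B$. Choose $e$ such that $\sigma^ex$ is regular. For $f\in M_\beta$, the section $f^*\sigma$ is a non-zero binary form of degree $b$, defined up to a scalar. We have $x\circ f=P/(f^*\sigma)^e$ for a tuple $P$ of forms of degree $eb$. The pair $(f^*\sigma,P)$ defines an injective morphism from $M_\beta$ to the total space $\mathbb E$ of a vector bundle over $\PP^b$.

Normalize $f^*\sigma$ to have norm one. Along a sequence, $\ell(f)\to0$ if and only if $x\circ f\to\infty$ in measure, that is, if and only if $P\to\infty$. Hence, for the induced map $\pi:T\to\mathbb E$,
\[H^j_\Phi(T,L)=H^j_c(\mathbb E,R\pi_*L).\]
The fibers of $\pi$ have codimension at least $n+1+b$. Thus $R\pi_*L[n+1+b]$ lies in non-negative perverse degrees \cite[4.2.4]{BBD}. Direct image with compact supports along the affine morphism $\mathbb E\to\PP^b$ preserves this property \cite[\S4.1]{BBD}. Such a complex on $\PP^b$ has no hypercohomology in degrees below $-b$. This proves \eqref{van}. By the spectral sequence of an \'etale atlas, \eqref{van} also holds for Deligne--Mumford stacks.

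Now let $\mathcal F$ be the extension by zero of $\F_p$ from $M_\beta$ to $G_\beta$. The group in the statement is $H^j_\Phi(G_\beta,\mathcal F)$. It can be computed on the stack, since the map to the coarse space is proper and is an isomorphism over $M_\beta$. For each stratum $i:T\to G_\beta$, the complex $i^!\mathcal F$ has locally constant cohomology sheaves, in non-negative degrees. The complex $R\Gamma_\Phi(G_\beta,\mathcal F)$ is an iterated extension of the $R\Gamma_\Phi(T,i^!\mathcal F)$, so we conclude by \eqref{van}, applied to the classes $\beta'$.
\end{proof}

\begin{prop}\label{extend}
Let $0<k<n$, and let $\alpha:\cD\to K(\F_p,k)$ be a map to an Eilenberg--MacLane space. For every $d$, there are $\eta>0$ and a map
\[\tilde\alpha:\coprod_{\deg\beta\le d}M_\beta\to K(\F_p,k)\]
such that $\tilde\alpha\circ q$ is continuous on each $G_\beta$, and $\tilde\alpha(f)=\alpha(\nu(f'))$ whenever $\ell(f)\le\eta$.
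\end{prop}
\begin{proof}
By compactness of the spaces $R_{d'}(Y')$, we have $f'\in\cN$ once $\ell(f)$ is small in terms of $d$. We argue by induction on $\deg\beta$; only finitely many classes occur.

The map $\tilde\alpha\circ q$ is already defined on $\partial G_\beta$. To check its continuity, let $x_j\to x$ in $\partial G_\beta$. After extraction, the $x_j$ have the same dual tree, and their main components and their tails converge separately as pointed stable maps. Since $x$ is obtained by gluing these limits, the main components converge to a point $y\in G_{\beta'}$ with $q(y)=q(x)$. The induction hypothesis applies to $\beta'$.

For small $\eta$, we thus have a continuous map $A_\eta\to K(\F_p,k)$, given by $\alpha\circ\nu$ where $\ell\circ q\le\eta$. The only obstruction to extending it over $G_\beta$ lies in $H^{k+1}(G_\beta,A_\eta;\F_p)$. By Lemma \ref{lef}, it vanishes after decreasing $\eta$.
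\end{proof}

\subsection{Approximate curves on complete intersections}
Let $F=(F_1,\dots,F_c)$ be forms in $N+1=n+c+1$ variables, whose degrees are positive and sum to $N+1$. In the space of $(N+1)$-tuples of binary forms of degree $d$, let $\cT_d(F,\delta)$ be the set of tuples $P$ of norm one such that all coefficients of the $F_j(P)$ have modulus less than $\delta$.

\begin{lem}\label{tube}
We have $H^k(\cT_d(F,\delta),\F_p)=0$ for $0<k<n$ and $\delta>0$.
\end{lem}
\begin{proof}
The space of tuples has dimension $A=(N+1)(d+1)$. There are $A'=(N+1)d+c$ coefficients $\phi_l$, which are homogeneous polynomials in $P$, and $A-A'=n+1$. The complement of $\cT_d$ in $\Sph^{2A-1}$ is covered by the $A'$ closed sets $\{|\phi_l|\ge\delta\}$.

Each intersection of these sets is a radial deformation retract of the set defined by the same inequalities in the closed unit ball. The latter has a basis of Stein neighbourhoods, hence no cohomology above degree $A$. By Mayer--Vietoris, the complement of $\cT_d$ has no cohomology in degrees $\ge A+A'$. Alexander duality gives $\tilde H_k(\cT_d,\F_p)=0$ when $2A-2-k\ge A+A'$, that is, when $k<n$.
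\end{proof}

\section{Topology of skeleta}
\subsection{Proof of theorem A}
Let $\alpha\in H^k(\cD,\F_p)$ with $0<k<n$. By Theorem C for $Y'$, applied cell by cell, the family $g$ of Lemma \ref{section} extends over the cone $K$ on $S$. Proposition \ref{perturb} for $(Y',D)$ gives families $g^\delta$ with no member in $D$. We apply it again to $(Y,B)$ and $\mu\circ g^\delta$, and obtain stably free families $f=f^{\delta,\delta'}$ in $Y$ with no member in $B$.

Their degrees are bounded by some $d$ independent of $\delta$ and $\delta'$. Take $\eta$ and $\tilde\alpha$ from Proposition \ref{extend} for this $d$. For fixed $\delta$, the lifts $f'_\kappa$ tend to $g^\delta_\kappa$, uniformly in $\kappa$, as $\delta'\to0$. Choosing $\delta$ and then $\delta'$ small, we ensure that for all $\kappa\in S$
\[\ell(f_\kappa)\le\eta,\qquad \dist(f'_\kappa,g_\kappa)<\eta_0.\]

The map $\kappa\mapsto\tilde\alpha(f_\kappa)$ is continuous on $K$. Indeed, if $\kappa_j\to\kappa$, a subsequence of the graphs of $f_{\kappa_j}$ converges to a stable map with main component $f_\kappa$. Stable freeness says that this limit belongs to some $G_\beta$, where $\tilde\alpha\circ q$ is continuous.

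On $S$ this map is $\alpha\circ\nu\circ f'$, which represents $\alpha|_S$ by Lemma \ref{section}. It extends over the cone, so $\alpha|_S=0$. This is \eqref{goal}. \qed

\subsection{Proof of theorem B}
Let $F_t$ be the equations of $X_t$, with coefficients holomorphic at $0$. We take $t>0$ small, and evaluate $|F_t|$ on unit vectors. On $\Y$, the function $|t|\dist(\cdot,\X)$ vanishes wherever $F$ does. By the \L ojasiewicz inequality there is an integer $a$ such that
\begin{equation}\label{loj}
|F_t(x_t)|=O(t^a)\quad\Longrightarrow\quad\dist(\iota_t(x_t),D)\to0 .
\end{equation}
We also take $a$ so large that $\iota_t$ has Lipschitz constant $O(t^{-a})$.

\begin{lem}\label{lift}
There are $d_0$ and continuous maps $f_t:S\to R_{d_0}(\PP^N)$, for small $t$, such that $\iota_t\circ f_{t,\kappa}\to g_\kappa$ in measure, uniformly in $\kappa$, and $|F_t\circ f_{t,\kappa}|\le t^{a+1}$ on a set of measure at least $1/2$.
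\end{lem}
\begin{proof}
\emph{Step 1: affine coordinates.} We regard $\X$ as a variety over an affine curve on which $t$ vanishes only at $0$. By Jouanolou's trick, some torsor under a vector bundle on $\X$ is affine. Over it, let $W$ be the space of trivializations of $\mathcal O_{\PP^N}(1)$ and of the $\mathcal O(D_i)$, the product of the latter being $1/t$. Then $W\subset\C^L$ is smooth and affine. Among its coordinates we include the homogeneous coordinates $x_0,\dots,x_N$ and the equations $y_i$ of the $D_i$, which satisfy $\prod y_i=t$. As $D$ has simple normal crossings, $y:W\to\C^h$ is smooth along $W_0=\{t=0\}$.

The family $g$ lifts to rational maps $w_\kappa:\PP^1\dashrightarrow W_0$ of bounded degree, continuous outside an exceptional set. To see this, cover $\X$ by finitely many affine open sets $O_1,O_2,\dots$ trivializing these torsors. Take a partition of unity $\pi_j$ on $S$ such that $g_\kappa$ meets $O_j$ for $\kappa\in\supp\pi_j$. For the affine torsor, average local sections with the weights $\pi_j(\kappa)$. For a line bundle with local generators $\sigma_j$, use $\sum_j\pi_j(\kappa)z^{je}\sigma_j(g_\kappa(z))$. For large $e$ the non-zero terms have distinct orders at infinity, so this section is not identically zero. The trivialization of $\mathcal O(D_h)$ is determined by the others.

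\emph{Step 2: solving $\prod y_i=t$.} For a rational function $u$, let $\|u\|=\exp\int\log|u|$. This size is multiplicative. In bounded degree it is continuous for convergence in measure, and the functions of size one form a compact set.

Write $y_i$ for $y_i\circ w_\kappa$, and let $b=1/(2h)$. Put $y_i'=y_i+t^bz^e$, where $e$ exceeds the degrees of the $y_i$. Since $-z^e$ is not a limit of functions of smaller degree, $\|y_i'\|\ge t^b/C$. Hence $u=t/\prod y_i'$ has size at most one. For a fixed $e'$ exceeding the degrees of these functions $u$, set
\[U_s=\|u\|^s\Big(1-s+s\,\frac u{\|u\|}+s(1-s)z^{e'}\Big),\qquad 0\le s\le1.\]
This path joins $1$ to $u$ through non-zero functions. By compactness, $\|U_s\|$ is uniformly comparable to $\|u\|^s$.

Let $\chi_i$ be a partition of unity on $S$ supported in the $S_i$. With $s_i=\sum_{j\le i}\chi_j(\kappa)$, define $\xi_i$ by
\[y_i+\xi_i=y_i'\,U_{s_i}/U_{s_{i-1}}.\]
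Then $\prod(y_i+\xi_i)=t$. If $\chi_i(\kappa)=0$ we have $\xi_i=t^bz^e$, and otherwise $y_i=0$. In both cases $\|\xi_i\|\le Ct^b$.

\emph{Step 3: formal lifting.} Fix $M$ with $bM\ge a+2$. Since $W_0$ is affine and $y$ is smooth along it, the inclusion extends to a morphism $\Psi:W_0\times\Spec\C[\xi]/(\xi)^M\to W$ with $y\circ\Psi=y+\xi$. Extend $\Psi$ to a polynomial map $W_0\times\C^h\to\C^L$. For $w$ in a compact set, the implicit function theorem puts $\Psi(w,\xi)$ within $O(|\xi|^M)$ of a point $w'\in W$ with $y(w')=y(w)+\xi$. We define
\[f_{t,\kappa}=[x\circ\Psi(w_\kappa,\xi)].\]

Outside a set of $z$ of arbitrarily small fixed measure, $w_\kappa(z)$ stays in a compact set and $\xi(z)=O(t^b)$, uniformly in $\kappa$. There, $f_{t,\kappa}(z)$ is within $O(t^{a+2})$ of a point of $X_t$, and this point is within $O(t^b)$ of $g_\kappa(z)$ in $\X$. This gives both estimates. The formulas are continuous in $\kappa$, and their degrees are bounded independently of $t$.
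\end{proof}

Set $d=d_0+n$ and $\cT_t=\cT_d(F_t,t^a)$. For small $t$, the map $P\mapsto\iota_t\circ[P]$ sends $\cT_t$ into $\cN$. Indeed, consider a sequence $t\to0$ and $P_t\in\cT_t$. We may assume that $P_t$ converges to a non-zero tuple. Then \eqref{loj} applies at almost every $z$, so every limit of the curves $\iota_t\circ[P_t]$, whose degrees are bounded, lies in $D$.

Let $\tilde S$ be the compact space of pairs $(\kappa,P)$, where $P$ is a unit tuple of degree $d$ representing $f_{t,\kappa}$. The forms $F_t(P)$ are $O(t^{a+1})$ on a set of measure $1/2$, hence so are their coefficients. Thus $P\in\cT_t$ for small $t$, and the composite
\[\tilde S\longrightarrow S\xrightarrow{\ \nu\circ\iota_t\circ f_t\ }\cD\]
factors through $\cT_t$. By Lemma \ref{tube} it kills $H^k(\cD,\F_p)$ for $0<k<n$.

The fibers of $\tilde S\to S$ are spheres of dimension at least $2n+1$, parametrizing common factors. By the Vietoris--Begle theorem, $H^k(S,\F_p)\to H^k(\tilde S,\F_p)$ is injective. Lemma \ref{section} now gives \eqref{goal}. \qed

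\section{Contractibility of the space of rational maps}
In this section, which is independent of the previous ones, $Z$ is smooth, projective and rationally connected. In particular it is simply connected.

\subsection{Families of smooth maps}
For $p\in\PP^1$ and $0<r\le1$, let $\rho_{p,r}(z)=r/(r^2+|z-p|^2)$. Up to bounded factors, these are the norms of the differentials of the M\"obius transformations.

\begin{defn}
A family $(u_\kappa)_{\kappa\in K}$ of $C^1$ maps $\PP^1\to Z$ is \emph{$m$-tame} if:
\begin{enumerate}
\item $u$ and $du$ are continuous outside a closed set $\Sigma\subset K\times\PP^1$ with at most $m$ points in each fiber;
\item for each $\kappa$ there are $p_j,r_j$ with $1+|du_\kappa|\le\rho:=m\sum_{j=1}^m\rho_{p_j,r_j}$.
\end{enumerate}
\end{defn}

No continuity is required of the $p_j$ and $r_j$. A family of rational maps is tame, with $m$ depending only on its two bounds. Indeed, locally on the compact moduli space of stable maps to $\PP^1\times\PP^r$ of class $(1,d)$, one can stabilize the domain by marked points and embed it in a product of projective lines by cross-ratios. The map is then locally a function with bounded derivatives of boundedly many M\"obius coordinates, which gives (2).

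The next statement is a form of non-abelian Poincar\'e duality; compare \cite[\S5.5.6]{Lu}.

\begin{prop}\label{top}
Every tame family over a sphere extends to a tame family over the ball.
\end{prop}
\begin{proof}
Fix $y_0\in Z$. For $\Gamma\subset\PP^1$ compact, a \emph{$\Gamma$-family} is a tame family which equals $y_0$ and has no exceptional point near $K\times\Gamma$. Call $\Gamma$ \emph{good} if every $\Gamma$-family over a compact polyhedron is homotopic, as a $\Gamma$-family, to the constant one. In that case $\Gamma$-families extend from spheres to balls. We must show that $\emptyset$ is good.

\emph{Step 1: non-empty connected sets are good.} Given a family, enlarge $\Gamma$ slightly to a connected surface with smooth boundary. Its complement is a finite union of discs. Identify the closure of each with the unit disc by a diffeomorphism. Replace $u(w)$ by $u(w/s)$ for $|w|<s$, and by $y_0$ elsewhere. As $s$ decreases from $1$ to $0$, we obtain a homotopy to the constant family. It is tame: the exceptional points move to the centers, and condition (2) is stable under dilations and bi-Lipschitz changes of coordinates.

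\emph{Step 2: non-empty finite disjoint unions $\Gamma$ of closed discs are good.} A \emph{bridge} is a finite set of disjoint rectangles, each meeting $\Gamma$ exactly in its two ends, whose union with $\Gamma$ is connected. Choose $m+1$ disjoint bridges. For each $\kappa$, one of them misses $\Sigma_\kappa$. Since $Z$ is simply connected, $u_\kappa$ is null-homotopic on that bridge, relative to a neighbourhood of its ends. By geodesic interpolation, this homotopy extends to nearby parameters.

We get a finite open cover $(K_a)$ of $K$, with a bridge and a $C^1$ null-homotopy over each $K_a$. Inside these bridges, choose pairwise disjoint thinner ones, one for each $a$. Perform the $a$-th homotopy on the $a$-th thin bridge, multiplying its time parameter by cut-off functions of $\kappa$ and of the transverse coordinate. These modifications have disjoint supports. Afterwards, there is an open cover $(K_a')$ such that we have a $\Gamma_a$-family over $K'_a$, where $\Gamma_a\supset\Gamma$ is connected.

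Triangulate $K$ so finely that each simplex $\sigma$ lies in some $K_a'$. Let $\Gamma_\sigma$ be the union of the $\Gamma_a$ with $\sigma\subset K_a'$. This set is good by Step 1, and it can only grow on passing to a face. We can thus construct a null-homotopy over each $\sigma$, as a $\Gamma_\sigma$-family, by induction on $\dim\sigma$.

\emph{Step 3: the empty set is good.} Repeat Step 2 with discs in place of bridges. The $\Gamma_a$ are now disjoint small discs, and the $\Gamma_\sigma$ are good by Step 2.
\end{proof}

\subsection{Grafting rational curves}
Theorem C follows from Proposition \ref{top} and the next statement.

\begin{prop}\label{graft}
For every $m$-tame family $(u_\kappa)$ there is a family of rational maps $(f_\kappa)$, with bounds depending only on $Z$ and $m$, such that $f_\kappa=u_\kappa$ whenever $u_\kappa$ is holomorphic.
\end{prop}

We will choose small constants $R$, $\gamma$, $\tau$, $\eps$, in this order. Constants written $C_0$ depend only on the data fixed in Step 1. Constants $C_1$ may also depend on $m$, and constants $C$ also on $\tau$. None depends on $\eps$ or $\kappa$.

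\begin{proof}
\emph{Step 1: the equation.} Through each point of $Z$ passes a very free rational curve \cite[IV.3.9]{Ko}. By deforming these curves, we obtain a finite open cover $(O_b)$ of $Z$ and holomorphic maps
\[s_{b,j}:O_b\times\PP^1\to Z,\qquad s_{b,j}(y,0)=y,\qquad 1\le j\le\dim Z,\]
such that the curves $s_{b,j}(y,\cdot)$ are free and the vectors $\partial_\lambda s_{b,j}(y,0)$ form a basis of $T_yZ$. We may assume that none of these curves lies in a given proper subvariety $Z_0$, and that all this holds on a neighbourhood of $\overline{O_b}$. For small $\lambda$, put $X_{b,j}(y,\lambda)=(\partial_ys_{b,j})^{-1}\partial_\lambda s_{b,j}$. Let $(\pi_b)$ be a partition of unity subordinate to $(O_b)$.

Suppose given disjoint coordinate discs $T\subset\PP^1$, called \emph{teeth}. Each has a center $w_T$, a \emph{strength} $a_T\in\C$, and a label $(b,j)$, and we write $s_T,X_T$ for $s_{b,j},X_{b,j}$. Let $\beta_T$ be a standard cut-off function, supported in $T$ and equal to $1$ on $\frac12T$. Set
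\[\lambda_T=\frac{a_T\beta_T}{w-w_T},\qquad\psi_T=\frac{\db\beta_T}{w-w_T}.\]
Then $\int dw\wedge\psi_T=2\pi i$ and $\int|\psi_T|\le C_0$. Given a map $v:\PP^1\to Z$ with $v(T)\subset O_b$, define $f=s_T(v,\lambda_T)$ on each tooth, and $f=v$ elsewhere. If $\lambda_T$ is small on $\supp\psi_T$, the chain rule shows that $f$ is holomorphic as soon as
\begin{equation}\label{eqv}
\db v+\sum_Ta_TX_T(v,\lambda_T)\psi_T=0.
\end{equation}

Embed $TZ$ as a smooth complex subbundle of $Z\times\C^L$, with orthogonal projections $\Pi_y$. There is a smooth map $E(y,\zeta)\in Z$, defined for small $\zeta\in\C^L$ and holomorphic in $\zeta$, with $E(y,0)=y$ and $\partial_\zeta E(y,0)=\Pi_y$. To construct it, average the maps $y'\mapsto(d\phi_y)^{-1}(\phi(y')-\phi(y))$ over holomorphic charts $\phi$ by a partition of unity in $y$, invert in $y'$, and compose with $\Pi_y$. Let $\Lambda(y,\zeta)$ be the inverse of the restriction of $\partial_\zeta E$ to $T_yZ$.

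We look for $v=E(u,\zeta)$, with $u=u_\kappa$ and $\zeta\in C^0(\PP^1,\C^L)$. Put
\[Q(\zeta)=\Lambda\,(d_yE\circ du)^{0,1},\qquad Y_T(\zeta,\lambda)=\Lambda X_T(v,\lambda).\]
These take values in $u^*TZ\subset\C^L$ and are holomorphic in $\zeta$. Moreover $Q(0)=\db u$ and $|Q(\zeta)|\le C_0|du|$. Equation \eqref{eqv} follows from
\begin{equation}\label{eqz}
\db\zeta=-\omega,\qquad\omega=Q(\zeta)+\sum_Ta_TY_T(\zeta,\lambda_T)\psi_T.
\end{equation}

On $\PP^1$, the operator $\db$ on functions has a right inverse $P$. Its kernel is $O(|z-w|^{-1})$, with gradient $O(|z-w|^{-2})$. Thus $\|P\omega\|_\infty\le C_0\|\omega\|_*$, where
\[\|\omega\|_*=\sup_z\int\frac{|\omega(w)|}{|z-w|}.\]
We will place the teeth and choose their strengths so that $P\omega$ is small. By scaling, the majorant $\rho$ satisfies
\begin{equation}\label{rho}
\|\rho\|_*+\int\rho^2+\sup_z\int\frac{\rho(w)^{1/2}}{|z-w|^{3/2}}\le C_1.
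\end{equation}

\emph{Step 2: cells.} For each level $k\ge5$, choose a maximal $2^{-k}$-separated set of points $z_c$. Call the indices $c$ \emph{cells}, and set $r_c=2^{-k}$. Let $D_c$ and $\hat D_c$ be the closed discs about $z_c$ of radii $2r_c$ and $10r_c$. At each level, fix a partition of unity $\chi_c$ supported in the $D_c$. Put
\[e_c^-=r_c\sup_{D_c}(1+|du|),\qquad e_c^+=r_c\sup_{\hat D_c}(1+|du|).\]
Call $c$ \emph{active} at $\kappa$ if $e_c^-\ge\tau\eps$ and $e_c^+\le\eps$.

If $c,c'$ are active and $D_{c'}\subset\hat D_c$, then $r_{c'}\ge\tau r_c$. Hence two active cells whose discs $D_c$ meet have radii within a factor $1/\tau$ of each other. The same holds for two active cells with $|z_c-p_j|\le4r_c$, for a given $j$.

On any other active cell, each $\rho_{p_j,r_j}$ varies by a bounded factor, so $r_c\rho\ge\eps/C$ throughout $D_c$. This gives $\int_{D_c}\rho^2\ge\eps^2/C$. It also gives $r_cr_j/(r_c^2+r_j^2)\ge\eps/C$ for some $j$. Therefore
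\begin{equation}\label{count}
\begin{gathered}
\text{at most $C\log(1/\eps)$ levels contain active cells,}\\
\text{and each contains at most $C\eps^{-2}$ of them.}
\end{gathered}
\end{equation}

The set $K_c=\{\kappa:\Sigma_\kappa\cap\hat D_c\ne\emptyset\}$ is closed. At a given level there are finitely many such sets, and each $\kappa$ lies in at most $C_1$ of them. By compactness, the same holds for sufficiently small neighbourhoods of these sets. So there are continuous functions $\theta_c:K\to[0,1]$, vanishing near $K_c$, such that at each level and each $\kappa$ at most $C_1$ of them differ from $1$.

The functions $e_c^\pm$ are continuous outside $K_c$. Multiplying $\theta_c$ by cut-off functions of $e_c^\pm$, we obtain continuous weights $\mu_c:K\to[0,1]$, supported where $c$ is active, with $\mu_c=\theta_c$ when $e_c^-\ge2\tau\eps$ and $e_c^+\le\eps/2$. For $c$ of level $k$, set
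\[\varphi_c=\mu_c\chi_c\prod_{l<k}\Big(1-\sum_{c'\text{ of level }l}\mu_{c'}\chi_{c'}\Big),\qquad\varphi_\infty=1-\sum_c\varphi_c.\]
We claim that
\begin{equation}\label{rest}
\|\varphi_\infty(1+|du|)\|_*\le C_1\tau+C\eps^{1/2}.
\end{equation}

Given $z$, take the first level, of radius $r$, at which all cells with $z\in D_c$ have $e_c^+\le\eps/2$. This is not level $5$, so some $z'$ with $|z-z'|\le24r$ has $\rho(z')\ge\eps/4r$. If $\varphi_\infty(z)\ne0$, one of these cells has $\mu_c<1$, and there are two cases.

If $e_c^-\ge2\tau\eps$, then $c$ is active and $\theta_c<1$. There are at most $C\log(1/\eps)$ such cells, and each contributes at most $C\eps$ to \eqref{rest}.

Otherwise $1+|du(z)|\le2\tau\eps/r$. If all $p_j$ are at distance at least $50r$ from $z$, this is at most $8\tau\rho(z')\le C_1\tau\rho(z)$. If not, then for some $j$
\[1+|du(z)|\le\min\Big(\rho(z),\frac{100\eps}{|z-p_j|}\Big)\le\frac{10\,\eps^{1/2}\rho(z)^{1/2}}{|z-p_j|^{1/2}}.\]
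The claim follows from \eqref{rho} and the inequality $x^{-1/2}y^{-1}\le x^{-3/2}+y^{-3/2}$.

\emph{Step 3: teeth and strengths.} In each $D_c$, with a stereographic coordinate $w$ centered at $z_c$, we place a \emph{primary} and a \emph{secondary} tooth for each label $(b,j)$, of radius $\sigma r_c$. For $\sigma=\sigma(\tau)$ small, we can choose them successively, level by level, so that the doubled discs $2T\subset D_c$ are disjoint whenever the radii of their cells are within a factor $1/\tau$. Indeed, each new tooth has to avoid a bounded number of earlier ones. By Step 2, the teeth of the cells active at a given $\kappa$ are disjoint.

For $i=(c,b)$, put $\mu_i=\mu_c\pi_b(u(z_c))$ and $\varphi_i=\varphi_c\pi_b(u(z_c))\le\mu_i$. We only use the teeth belonging to indices with $\mu_i\ne0$. They satisfy $v(T)\subset O_b$ for $\|\zeta\|_\infty<R$. Let $\delta\in\C$ be a parameter with $|\delta|<\eps$; it is needed only for Proposition \ref{perturb}. Give the secondary teeth of $i$ the strength $\delta\mu_ir_c$. Define the strengths of its primary teeth by the linear system
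\begin{equation}\label{moment}
\Pi_{u(z_c)}\int dw\wedge\Big(\varphi_iQ(\zeta)+\sum_{T\text{ of }i}a_TY_T(\zeta,0)\psi_T\Big)=0 .
\end{equation}
The coefficient of $a_T$ is within $C_0(\eps+\|\zeta\|_\infty)$ of $2\pi\sqrt{-1}\,X_T(u(z_c),0)$. For $R$ small the system thus has a unique solution, holomorphic in $(\zeta,\delta)$, and
\begin{equation}\label{size}
|a_T|\le C_0\,\eps\mu_ir_c.
\end{equation}
In particular $|\lambda_T|\le C\eps$ on $\supp\psi_T$.

\emph{Step 4: solving the equation.} Write $\omega=\varphi_\infty Q+\sum_i\omega_i$, where $\omega_i$ is the sum of $\varphi_iQ$ and the terms of \eqref{eqz} given by the teeth of $i$. The form $\omega_i$ is supported in $D_c$, and
\[|\omega_i|\le C\eps/r_c,\qquad\Big|\int dw\wedge\omega_i\Big|\le C\eps^2r_c.\]
The second bound follows from \eqref{moment}, since both $\lambda_T$ and $\Pi_{u(z)}-\Pi_{u(z_c)}$ are $O(\eps)$ on the relevant supports. With $d_c=1+|z-z_c|/r_c$, the kernel estimates give
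\[|P\omega_i(z)|\le C\big(\eps^2d_c^{-1}+\eps\,d_c^{-2}\big).\]
Over at most $C\eps^{-2}$ cells of one level, we have $\sum d_c^{-1}\le C/\eps$ and $\sum d_c^{-2}\le C\log(1/\eps)$. By \eqref{count} and \eqref{rest},
\[\|P\omega\|_\infty\le C_1\tau+C\eps^{1/2}+C\eps\log^2(1/\eps)\le\gamma,\]
once $\tau$ and then $\eps$ are small enough.

Thus $\zeta\mapsto P\omega$ is a holomorphic map from the ball of radius $R$ in $C^0(\PP^1,\C^L)$ to the ball of radius $\gamma\ll R$. By the Cauchy inequalities, it is a contraction on the ball of radius $R/2$. For every constant $\zeta_0\in\C^L$ with $|\zeta_0|<R/4$, the equation
\[\zeta=\zeta_0-P\omega\]
therefore has a unique solution in that ball, holomorphic in $(\zeta_0,\delta)$. For each $\kappa$ the form $\omega$ is bounded, so $\zeta\in W^{1,4}$ and the chain rule applies. We obtain holomorphic maps $f_\kappa:\PP^1\to Z$. If $u_\kappa$ is holomorphic and $(\zeta_0,\delta)=0$, then $\zeta$ and all strengths vanish, and $f_\kappa=u_\kappa$.

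\emph{Step 5: the $f_\kappa$ form a family.} The homology class of $f_\kappa$ is that of $u_\kappa$, plus the class of a curve $s_T(y,\cdot)$ for each tooth of non-zero strength. Its degree is bounded, by \eqref{rho} and \eqref{count}.

Suppose that $\zeta_\kappa(z)$ is continuous outside $\Sigma$. The strengths are then continuous on $K$, because $\mu_c$ vanishes near $K_c$. Near a point outside $\Sigma$, the differential $du$ is bounded, so all cells of high level are inactive. Hence $\omega$ is continuous outside $\Sigma$. Moreover $\|\omega\|_*$ is bounded uniformly in $\kappa$, so the mass of $\omega$ on a disc of radius $s$ is $O(s)$. It follows that $P\omega$ is continuous outside $\Sigma$. By iteration and uniform convergence, so is the fixed point $\zeta$.

Consequently $f$ is continuous outside the union of $\Sigma$ and the sets $\supp\mu_i\times\{w_T\}$, for $T$ a tooth of $i$. This union is closed, since active cells of growing level accumulate only on $\Sigma$. Its fibers have bounded cardinality by \eqref{count}.
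\end{proof}

\subsection{Proof of proposition \ref{perturb}}
We may assume $\dim Z>0$. Apply the above construction to the holomorphic family $u=g$, with $\zeta_0=0$ and $0<\delta<\eps$. The bounds on the resulting family $f^\delta$ do not depend on $\delta$.

The solution $\zeta$ vanishes at $\delta=0$, so the Schwarz lemma gives $\|\zeta\|_\infty\le\gamma\delta/\eps$. As $Q(0)=0$, we have $|Q(\zeta)|\le C_0\gamma\delta/r_c$ on active cells. By \eqref{moment}, the primary strengths satisfy $|a_T+\delta\mu_ir_c|\le C_0(\gamma+\eps)\delta\mu_ir_c$. Hence, for all teeth,
\begin{equation}\label{on}
\tfrac12\delta\mu_ir_c\le|a_T|\le2\delta\mu_ir_c.
\end{equation}
In particular $f^\delta_\kappa\to g_\kappa$ in measure, uniformly in $\kappa$.

By \eqref{rest}, for each $\kappa$ some $\mu_i$ is non-zero. On a tooth of $i$, the function $\lambda_T$ takes every value in $\PP^1$, while $v$ stays within $C_0(\gamma+\eps)$ of $u(z_c)$. By compactness, all curves $s_{b,j}(y,\cdot)$ leave a fixed neighbourhood of $Z_0$. For $\gamma$ and $\eps$ small, $f^\delta_\kappa$ is therefore not contained in $Z_0$.

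It remains to prove stable freeness, for fixed $\delta$. By \eqref{on}, the teeth in use keep non-zero strength when $\zeta_0$ varies near $0$. Differentiating in $\zeta_0$ thus gives $L$ holomorphic sections of $f_\kappa^*TZ$. Outside the teeth in use they equal $\dot v$, and they span $TZ$ there with a uniformly bounded right inverse, because $\partial\zeta/\partial\zeta_0$ is close to the identity. On a tooth they equal
\[\partial_ys_T\cdot\dot v+\frac{\dot a_T}{a_T}\,\lambda\partial_\lambda s_T.\]
The ratio $\dot a_T/a_T$ is bounded by \eqref{size}, \eqref{on} and the Cauchy inequalities, and $\lambda\partial_\lambda$ is a global vector field on $\PP^1$. So the sections are bounded uniformly in $\kappa$.

Let $F$ be a non-constant limit of $f_{\kappa_j}\circ M_j$ on the complement $\Omega$ of a finite set. After extraction, our sections converge to bounded holomorphic sections on $\Omega$, which extend to sections of $F^*TZ$. Suppose that, for some compact $A\subset\Omega$ and infinitely many $j$, the set $M_j(A)$ is not contained in the teeth in use. Then the limiting sections span at a point of $A$, and $F$ is free.

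Otherwise, every compact connected subset of $\Omega$ is eventually mapped into a single tooth $T_j$. Rescale $T_j$ to the unit disc. By Liouville's theorem, a subsequence of $M_j$ tends to a constant. The maps $v$ are equicontinuous on the rescaled teeth, since they take values in a small ball and $\db v$ is bounded on $2T_j$ by \eqref{eqv}. After extraction, $v\circ M_j$ tends to a constant $y$, and $\lambda_{T_j}\circ M_j$ tends to a M\"obius transformation or to a constant. Hence $F$ is a reparametrization of one of the free curves $s_{b,j}(y,\cdot)$. \qed

\section{Applications and remarks}
\subsection{The homeomorphism type}
By the topological Poincar\'e conjecture, the complexes of Theorems A and B are homeomorphic to spheres whenever they are manifolds. This can sometimes be checked with Theorem A itself.

\begin{cor}\label{homeo}
Let $Y$ be smooth and projective of dimension $n+1$, and let $B\in|-K_Y|$ be a simple normal crossing divisor with a zero-dimensional stratum. If $Y\setminus B$ and all open strata of $B$ are affine, then $\cD(Y,B)$ is homeomorphic to $\Sph^n$.
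\end{cor}
\begin{proof}
The link of a cell is the dual complex of the corresponding stratum with its boundary. By adjunction and Theorem A, it is a homotopy sphere of the appropriate dimension; in dimensions $0$ and $1$ this is elementary. A polyhedron with such links is a topological manifold, by \cite{Ed} for $n\ge5$ and by the Poincar\'e conjecture in dimension at most three otherwise. We conclude by Theorem A.
\end{proof}

\subsection{Curve classes}
Proposition \ref{graft}, applied to a single map, shows that $H_2(Z,\Z)=\pi_2(Z)$ is generated by classes of rational curves when $Z$ is smooth, projective and rationally connected. This is the integral Hodge property for curves studied by Voisin \cite{Vo}. The case of a single map is close to the construction of \cite{Go}, and we claim no priority for it.

\subsection{Singular pairs}
Smoothness of $Y$ enters our argument through the existence of free curves and their dimension count. It cannot simply be dropped from Theorem A. The quotient of $(\PP^1)^4$, with its toric boundary, by simultaneous inversion has affine interior and dual complex $\mathbb{RP}^3$. Its smooth locus is not simply connected, which suggests the following question.

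\begin{qu}
Does Theorem A hold when $Y$ has klt singularities and simply connected smooth locus?
\end{qu}

A proof along the above lines would require, to begin with, very free rational curves contained in the smooth locus of $Y$.

\begin{thebibliography}{dFKX}
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[BL]{BL} H. Blum, Y. Liu, \emph{Valuative independence for Calabi--Yau varieties}, arXiv:2604.27890.
\bibitem[BJ]{BJ} S. Boucksom, M. Jonsson, \emph{Tropical and non-Archimedean limits of degenerating families of volume forms}, J. \'Ec. polytech. Math. 4 (2017).
\bibitem[Da]{Da} V. Danilov, \emph{Polyhedra of schemes and algebraic varieties}, Mat. Sb. 97 (1975).
\bibitem[dFKX]{dFKX} T. de Fernex, J. Koll\'ar, C. Xu, \emph{The dual complex of singularities}, Adv. Stud. Pure Math. 74 (2017).
\bibitem[Do]{Do} S. Donaldson, \emph{The approximation of instantons}, Geom. Funct. Anal. 3 (1993).
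\bibitem[Ed]{Ed} R. Edwards, \emph{The topology of manifolds and cell-like maps}, Proc. ICM Helsinki 1978.
\bibitem[Ga]{Ga} D. Gaitsgory, \emph{Contractibility of the space of rational maps}, Invent. Math. 191 (2013).
\bibitem[Go]{Go} A. Gournay, \emph{A Runge approximation theorem for pseudo-holomorphic maps}, Geom. Funct. Anal. 22 (2012).
\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.
\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[KX]{KX} J. Koll\'ar, C. Xu, \emph{The dual complex of Calabi--Yau pairs}, Invent. Math. 205 (2016).
\bibitem[KS]{KS} M. Kontsevich, Y. Soibelman, \emph{Homological mirror symmetry and torus fibrations}, in Symplectic geometry and mirror symmetry, World Scientific, 2001.
\bibitem[Li1]{Li1} Y. Li, \emph{Degeneration of Calabi--Yau metrics and canonical basis}, arXiv:2505.11087.
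\bibitem[Li2]{Li2} Y. Li, \emph{Valuative independence and metric SYZ conjecture}, arXiv:2605.00516.
\bibitem[Lu]{Lu} J. Lurie, \emph{Higher algebra}, 2017.
\bibitem[Ma]{Ma} M. Mauri, \emph{The dual complex of log Calabi--Yau pairs on Mori fibre spaces}, arXiv:1808.03706.
\bibitem[MM]{MM} M. Mauri, J. Moraga, \emph{Birational complexity and dual complexes}, arXiv:2402.10136.
\bibitem[MiMo]{MiMo} M. Micallef, J. D. Moore, \emph{Minimal two-spheres and the topology of manifolds with positive curvature on totally isotropic two-planes}, Ann. of Math. 127 (1988).
\bibitem[NX]{NX} J. Nicaise, C. Xu, \emph{The essential skeleton of a degeneration of algebraic varieties}, Amer. J. Math. 138 (2016).
\bibitem[PS]{PS} L. Pille-Schneider, \emph{Hybrid convergence of K\"ahler--Einstein measures}, arXiv:1911.03357.
\bibitem[Vo]{Vo} C. Voisin, \emph{Remarks on curve classes on rationally connected varieties}, Clay Math. Proc. 18 (2013).
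\end{thebibliography}
\end{document}
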